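\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{assumption}[lem]{Assumption}
\newtheorem{defi}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\tp}{\tilde p}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\Reg}{{\rm Reg}}

\title{Lipschitz continuity and partial regularity of the free boundary
in a porous medium equation with advection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the porous medium equation with a smooth drift and a reaction term, in any
dimension. We prove that the front by which a solution enters an initially empty region is
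a Lipschitz graph in Lagrangian coordinates, and that the pressure is nondegenerate there.
This holds at all times, with no monotonicity assumption and no nondegeneracy of the data.
We then show that this $N$-dimensional front is of class $C^{1,\alpha}$ outside a closed
set of Hausdorff dimension at most $N-\ep$. For the classical porous medium equation it is
$C^\infty$ outside that set.
\end{abstract}

\section{Introduction}\label{s:intro}

This paper deals with the free boundary of nonnegative solutions of
\[
(P)\qquad u_t=\Delta(u^m)-\n\cdot(u\,b)+u\,h(t,x,u)\,,
\]
where $m>1$, $x\in\R^N$ and $N\geq2$. We ask how regular the boundary of $\{u>0\}$ is,
once it has started to move through the surrounding flow.

\begin{assumption}[Coefficients]\label{H1}
The vector field $b(t,x)$ is smooth on $\R\times\R^N$ and bounded together with its
derivatives. The growth rate $h$ is smooth on $\R\times\R^N\times[0,\infty)$.
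\end{assumption}

We write $\Phi(t,s,x)$ for the value at time $t$ of the solution of $X'=b(t,X)$, $X(s)=x$.
The point $y$ is called the {\it label} of the trajectory $t\mapsto\Phi(t,0,y)$.

\begin{assumption}[Initial vacuum]\label{H2}
Let $\omega\subset\R^N$ be open and $0<T\leq\infty$. The function $u\geq0$ is continuous on
$\{(t,\Phi(t,0,y)):0\leq t<T,\ y\in\omega\}$, it is a weak solution of $(P)$ in the
interior of this set, and $u(0,\cdot)=0$ in $\omega$.
\end{assumption}

\begin{rem}
Nothing is required on the lateral boundary. For the Cauchy problem with an arbitrary
bounded datum $u_0\geq 0$ one takes $\omega=\R^N\setminus{\rm Supp}\,u_0$. Boundary value
problems and unbounded solutions are covered as well.
\end{rem}

Set $\mu:=m-1$ and $D_t:=\partial_t+b\cdot\n$. Where it is positive, the pressure
$p:=\frac{m}{m-1}u^{m-1}$ is smooth and solves
\begin{equation}\label{pressure}
D_tp=\mu p\Delta p+|\n p|^2+p\,G(t,x,p)\,,\qquad G:=\mu(h-\n\cdot b)\,.
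\end{equation}
We define the Lagrangian pressure and the {\it arrival time} by
\[
\tp(t,y):=p(t,\Phi(t,0,y))\,,\qquad \tau(y):=\inf\{t\in[0,T):\tp(t,y)>0\}\,,
\]
with $\tau(y):=T$ if the set is empty.

\vskip4pt\noindent{\bf Motivation and background.}
Equation $(P)$ describes a gas in a porous medium, or a population that avoids crowding,
carried by a current or by a chemical gradient. The choice $h=1-u$, $b=\n v$ gives the
degenerate Fisher-KPP equation with advection of Alfaro and Logak \cite{AL}. The choice
$h=0$, $b=0$ gives
\begin{equation}\label{pme}
u_t=\Delta(u^m)\,,
\end{equation}
for which the standard reference is \cite{V}. Already for \eqref{pme} the free boundary is
not smooth. It may wait before moving, two parts of it may collide, and holes may close
with infinite speed \cite{AG}. Regularity results have therefore relied on assumptions
that exclude some of these events: short or large times, special data, monotonicity or
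flatness. Our aim is to describe the moving front without any of them.

\vskip4pt\noindent{\bf Formal analysis.}
We start from two devices of \cite{AL}. The first is to carry the comparison functions
along the flow $\Phi$, which cancels the drift. The second is to multiply a sharp front by
an amplitude close to one and to shift it at the same time. Unlike an additive
perturbation, this respects the vacuum, and the errors it creates near the free boundary
are absorbed by the velocity of the shift.

In \cite{AL} the front so modified is a travelling wave. We modify the unknown solution
itself. That is, we try to show that $e^{As}\tp(t+s,y')\geq\tp(t,y)$ whenever
$|y'-y|\leq s\phi$, where the radius $\phi\geq0$ is carried by the flow and is supported in
the initial vacuum. As $s\to0$ this becomes
\[
w:=D_tp+Ap-\phi|\n p|\geq0\,.
\]
Letting $\phi$ decay like $e^{-\Lambda t}$ gains a term $\Lambda\phi|\n p|$ in the equation
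for $w$. The strain of the flow and the variations of $\phi$ cost $p|\n p|/\phi$, which
seems much worse where $\phi$ is small. However, an inequality of Li-Yau type shows that
$w$ can only vanish where $p\leq2\phi^2$. There the two terms have the same order, and the
maximum principle applies. The resulting estimate is local and stable under rescaling, so
it can be used again at small scales, including near singular points. This leads to partial
regularity.

\vskip4pt\noindent{\bf Plan.}
The results are stated and discussed in Section \ref{s:results}. Section \ref{s:comp}
collects standard facts on $(P)$. In Section \ref{s:vacuum} we estimate the pressure as it
enters the vacuum, and in Section \ref{s:front} we bound the speed of the front from below.
Flat fronts are studied in Section \ref{s:flat}. The partial regularity theorem and its
corollaries are proved in Section \ref{s:proof}.

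\section{Results and comments}\label{s:results}

For \eqref{pme} with general data, Caffarelli and Friedman \cite{CF} proved that the moving
part of the free boundary is a H\"older graph $t=\tau(x)$. Caffarelli, V\'azquez and
Wolanski \cite{CVW} obtained a Lipschitz graph for large times, or under a nondegeneracy
condition on the initial pressure. For nondegenerate data, higher regularity is known for
short times \cite{DH} and for large times \cite{CW}, \cite{K}. Kienzler, Koch and V\'azquez
\cite{KKV} showed that flat solutions are smooth, and deduced that every compactly
supported solution is eventually smooth.

In the presence of a drift, Kim and Zhang \cite{KZ} proved a H\"older rate of expansion
relative to the trajectories. They obtained nondegeneracy and $C^{1,\alpha}$ regularity
under further hypotheses, which include monotonicity in a cone of directions. Bounds on the
dimension of the free boundary are given in \cite{TZ}.

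To our knowledge, both Lipschitz continuity and regularity at almost every point were open
for general solutions, even for \eqref{pme}. Our first result settles the former question.
For a ball $B\subset\subset\omega$ and $T_1<T$ we define the tube
$\TT(B):=\{(t,\Phi(t,0,y)):0\leq t\leq T_1,\ y\in\overline B\}$.

\begin{thm}[Lipschitz continuity and nondegeneracy]\label{th:lip}
Let $B\subset\subset B^*\subset\subset\omega$ be concentric balls and $0<T_1<T$. There
exist $A,\kappa>0$ such that the following holds.
\begin{enumerate}
\item[(i)] In $\TT(B)\cap\{p>0\}$ we have
\begin{equation}\label{speed}
D_tp+Ap\geq\kappa|\n p|\,.
\end{equation}
\item[(ii)] In $[0,T_1]\times B$, $\tp(t,y)>0$ if and only if $t>\tau(y)$. The function
$\min(\tau,T_1)$ is positive and Lipschitz continuous in $B$, with constant $1/\kappa$.
\item[(iii)] If $y\in B$, $\tau(y)<t\leq T_1$ and $0<r\leq\kappa$, then
\begin{equation}\label{nondeg}
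\max_{\overline B_r(y)}\tp(\tau(y),\cdot)\geq\kappa r\,,\qquad
\tp(t,y)\geq\kappa\,(t-\tau(y))\,.
\end{equation}
\end{enumerate}
The constants depend only on $N$, $m$, $T_1$, the two radii, an upper bound $M$ for $p$ in
$\TT(B^*)$, and an upper bound for the size $K$ of the coefficients defined in
\eqref{size}.
\end{thm}

Thus the front is the Lipschitz hypersurface $\{(\tau(y),\Phi(\tau(y),0,y))\}$,
parametrized by the open set $\omega_*:=\{y\in\omega:\tau(y)<T\}$. We denote by $\Reg$ the
set of $y\in\omega_*$ at which $\tau$ is differentiable with $\n\tau(y)\neq0$, and we put
$\Sigma:=\omega_*\setminus\Reg$.

\begin{thm}[Partial regularity]\label{th:partial}
There exist $\alpha,\ep\in(0,1)$, depending only on $N$ and $m$, such that
\begin{enumerate}
\item[(i)] the set $\Reg$ is open and $\tau\in C^{1,\alpha}_{loc}(\Reg)$;
\item[(ii)] the Hausdorff dimension of $\Sigma$ is at most $N-\ep$;
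\item[(iii)] for equation \eqref{pme}, $\tau\in C^\infty(\Reg)$ and the pressure is
$C^\infty$ up to the corresponding part of the front.
\end{enumerate}
\end{thm}

Lipschitz continuity is optimal. For \eqref{pme}, the two plane fronts
$p=(t-1+|x_N|)^+$, $t<1$, collide at $t=1$ and give $\tau=1-|x_N|$. Here $\Sigma$ has
dimension $N-1$. Waiting times show that the labels on the boundary of the initial support
must be left out. We do not know whether $N-\ep$ can be replaced by $N-1$, and we do not go
beyond $C^{1,\alpha}$ when a drift or a reaction is present.

\begin{cor}[Almost every time]\label{cor:time}
For almost every $t\in(0,T)$, the interface
$\Gamma_t:=\Phi(t,0,\omega)\cap\partial\{u(t,\cdot)>0\}$ has locally finite
$(N-1)$-dimensional Hausdorff measure. It is a $C^{1,\alpha}$ hypersurface ($C^\infty$ for
\eqref{pme}) outside a relatively closed set of dimension at most $N-1-\ep$.
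\end{cor}

Monsaingeon, Novikov and Roquejoffre \cite{MNR} constructed travelling waves of $(P)$ in a
shear flow. They asked whether the free boundary is nondegenerate and how regular it is.
Computations in \cite{Mon} suggested that it is nondegenerate and may have corners. We
confirm the first prediction and disprove the second.

\begin{cor}[Waves in a shear flow]\label{cor:shear}
Let $N=2$, $h=0$, $b=(a(x_2),0)$, and let $c$ be a constant with $c+a>0$. Let
$p=\pi(x_1+ct,x_2)$ be the pressure of a continuous weak solution, with
$\{\pi>0\}=\{x_1>I(x_2)\}$ and $I$ bounded. Then $I$ is locally Lipschitz, and near each
free boundary point $\partial_1\pi$ has a positive lower bound in $\{\pi>0\}$. If $I$ has
both one-sided derivatives at a point, they are equal and $I$ is $C^{1,\alpha}$ near that
point.
\end{cor}

\section{Comparison principle, rescaling for $(P)$}\label{s:comp}

A weak solution is a continuous function $u\geq0$, with $\n u^m\in L^2_{loc}$, that
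satisfies $(P)$ in the sense of distributions. Sub- and super-solutions are defined with
inequalities. We use the same words for the corresponding pressures. Since our statements
are local, we cut $h$ off outside a large compact set. Then the {\it size}
\begin{equation}\label{size}
K:=\sup\left(|\n b|+|\n^2b|+|G|+|pG_p|+|\n_xG|+|G_t+b\cdot\n_xG|\right)
\end{equation}
is finite. On bounded time intervals it controls the first two space derivatives of $\Phi$.
Only these bounds on the flow are used in Sections \ref{s:vacuum} and \ref{s:front}, so
trajectories may equally be labelled by their positions at another time.

In the variables $(t,y)$ a tube is a cylinder and the drift disappears. Indeed
$\tilde u(t,y):=u(t,\Phi(t,0,y))$ solves
\[
(J\tilde u)_t=\n_y\cdot\left(J\,(D_y\Phi^TD_y\Phi)^{-1}\n_y\tilde u^m\right)+J\tilde u\,h\,,
\qquad J:=\det D_y\Phi\,.
\]
The following facts are classical for such equations. See \cite{ACP}, \cite{V} for the
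duality and approximation methods, \cite{DB} for continuity up to the boundary and
\cite{DF} for H\"older estimates.

\begin{thm}[Comparison and approximation]\label{th:standard}
Consider $(P)$ in a tube.
\begin{enumerate}
\item[(i)] A continuous sub-solution and a continuous super-solution which are ordered on
the parabolic boundary are ordered in the tube.
\item[(ii)] Continuous data $u\geq0$ on the parabolic boundary determine a unique
continuous solution. The solutions with data $u+1/k$ are positive, smooth inside, and
converge to it uniformly as $k\to\infty$.
\item[(iii)] Solutions satisfy interior H\"older estimates. On tubes of unit size, and for
$K\leq 1$, these depend only on $N$, $m$ and an upper bound for the solution.
\end{enumerate}
\end{thm}

We call {\it approximate pressures} those given by $(ii)$ in $\TT(B^*)$, for $k$ so large
that they are at most $M+1$. They are constant at $t=0$, hence smooth up to $t=0$ away from
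the lateral boundary. They converge with their derivatives in the interior of $\{p>0\}$.

Given a point $(t_0,x_0)$ and $r,s\in(0,1]$, the {\it $(r,s)$-rescaling} of $p$ at that
point is
\begin{equation}\label{rescale}
\hat p(t,x):=\frac{s}{r^2}\,p\big(t_0+st,\ \Phi(t_0+st,t_0,x_0)+rx\big)\,.
\end{equation}
With $X:=\Phi(t_0+st,t_0,x_0)$, it solves \eqref{pressure} with the coefficients
\[
\hat b=\frac sr\big(b(t_0+st,X+rx)-b(t_0+st,X)\big)\,,\qquad
\hat G=s\,G\Big(t_0+st,X+rx,\frac{r^2}{s}\hat p\Big)\,.
\]
Their size is at most $sK$, and $\hat b(t,0)=0$. We label the rescaled trajectories by
their positions at the new time $0$. The new arrival time is then
\begin{equation}\label{rescale-tau}
\hat\tau(y)=\frac{\tau(\Phi(0,t_0,x_0+ry))-t_0}{s}\,.
\end{equation}

\section{Entering the vacuum}\label{s:vacuum}

Let $B'$ be the concentric ball halfway between $B$ and $B^*$. In this section and the
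next, constants depend on the quantities listed in Theorem \ref{th:lip}, and on $\theta$
where it appears.

\begin{thm}[Estimates on the pressure]\label{th:vac}
The following properties hold.
\begin{enumerate}
\item[(i)] For each $\theta\in[1/2,1)$ there is $A_\theta>0$ such that
\begin{equation}\label{LY}
D_tp+A_\theta p\geq\theta|\n p|^2\quad\text{ in }\TT(B')\cap\{p>0\}\,.
\end{equation}
The same is true for the approximate pressures.
\item[(ii)] Let $y,y'\in B'$, $0\leq t<t'\leq T_1$ and $\tp(t',y')=0$. Then, with
$L:=\sup|D_y\Phi|$,
\begin{equation}\label{harnack}
\tp(t,y)\leq\frac{L^2}{2}\,e^{A_{1/2}(t'-t)}\,\frac{|y-y'|^2}{t'-t}\,.
\end{equation}
\item[(iii)] There is $c_0>0$ with the following property. Let $r,s\in(0,1]$,
$\overline B_r(y_0)\subset\omega$ and $0\leq t_1\leq T_1-s$. If $\tp(t_1,\cdot)=0$ in
$B_r(y_0)$ and $\tp\leq c_0r^2/s$ in $[t_1,t_1+s]\times B_r(y_0)$, then
\begin{equation}\label{finite}
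\tp=0\quad\text{ in }[t_1,t_1+s]\times B_{r/2}(y_0)\,.
\end{equation}
\end{enumerate}
\end{thm}

Inequality \eqref{LY} is a local form of the Aronson-B\'enilan estimate \cite{AB}. Without
drift and reaction, such a form is due to Lu, Ni, V\'azquez and Villani \cite{LNVV}, and
like them we follow the method of Li and Yau \cite{LiYau}. Statements like $(iii)$ go back
to \cite{CF}.

\subsection{The linearized operator}

Let $p$ be an approximate pressure and $g:=|\n p|$. We define
\[
\LL w:=D_tw-\mu p\Delta w-2\n p\cdot\n w-\mu w\Delta p\,,
\]
and note the product rule
\begin{equation}\label{product}
\LL(\phi w)=\phi\LL w+w\left(D_t\phi-\mu p\Delta\phi-2\n p\cdot\n\phi\right)
-2\mu p\n\phi\cdot\n w\,.
\end{equation}
We write $p_i:=\partial_ip$ and sum over repeated indices. We apply $\partial_i$ and $D_t$
to \eqref{pressure}, using $D_tp_i=\partial_iD_tp-\partial_ib_j\,p_j$ and
$D_t\Delta p=\Delta D_tp-2\partial_ib_j\,p_{ij}-\Delta b\cdot\n p$. This gives
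\begin{align*}
\LL p_i={}&-\partial_ib_j\,p_j+(G+pG_p)p_i+pG_{x_i}\,,\\
\LL(D_tp)={}&-\mu p\,(2\partial_ib_j\,p_{ij}+\Delta b\cdot\n p)-2\partial_ib_j\,p_ip_j\\
&+(G+pG_p)D_tp+p\,(G_t+b\cdot\n_xG)\,.
\end{align*}
Since $pg\leq C(p+g^2)$, we obtain
\begin{equation}\label{Lbounds}
|\LL p_i|\leq C(g+p)\,,\qquad
|\LL(D_tp)|\leq C\left(p|\n^2p|+g^2+|D_tp|+p\right)\,.
\end{equation}
Moreover \eqref{pressure} and \eqref{product} yield
\begin{equation}\label{Lp}
\LL p=-D_tp+2pG\,,\qquad \LL(g^2)=2p_i\LL p_i+\mu g^2\Delta p-2\mu p|\n^2p|^2\,.
\end{equation}

\subsection{Proof of \eqref{LY} and \eqref{harnack}}

It suffices to prove \eqref{LY} for approximate pressures. Set
\[
Y:=\frac{g^2}{p}\,,\qquad Z:=\frac{\theta g^2-D_tp}{p}\,,\qquad
\PP:=D_t-\mu p\Delta-2m\n p\cdot\n\,.
\]
By \eqref{product}, $\LL(Zp)=Z\LL p+p\,\PP Z$. Hence \eqref{Lbounds}, \eqref{Lp} and
$g\leq C\sqrt Y$ give
\[
\PP Z\leq-2\theta\mu|\n^2p|^2+\theta Y\mu\Delta p+Z\,\frac{D_tp}{p}
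+C\left(|\n^2p|+Y+|Z|+1\right)\,.
\]
We substitute $D_tp/p=\theta Y-Z$ and $\mu\Delta p=-(1-\theta)Y-Z-G$. The terms in $YZ$
cancel, leaving $-\theta(1-\theta)Y^2-Z^2$. By Young's inequality there is $c>0$ such that
\begin{equation}\label{PZ}
\PP Z\leq-c\,(Y^2+Z^2)+C\,.
\end{equation}

Take $\eta\in C_c^\infty(B^*)$ with $0\leq\eta\leq1$ and $\eta=1$ on $B'$, and let
$\zeta(t,x):=\eta^2(\Phi(0,t,x))$. Then $D_t\zeta=0$, $|\n\zeta|^2\leq C\zeta$ and
$|\Delta\zeta|\leq C$. At $t=0$ we have $Z=-G\leq K$. Suppose that $\zeta Z$ attains a
positive maximum over $\TT(B^*)$ at a positive time. At that point
$\zeta\n Z=-Z\n\zeta$, so that
\[
0\leq\PP(\zeta Z)=\zeta\PP Z+Z\PP\zeta+2\mu pZ\frac{|\n\zeta|^2}{\zeta}
\leq\zeta\PP Z+CZ\big(1+\sqrt{\zeta Y}\big)\,.
\]
Multiplying by $\zeta$ and using \eqref{PZ}, we find
\[
(\zeta Y)^2+(\zeta Z)^2\leq C\big(1+\zeta Z+\zeta Z\sqrt{\zeta Y}\big)\,.
\]
This bounds $\zeta Z$ and proves \eqref{LY}.

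Next let $y(\cdot)$ be affine, with $y(t)=y$ and $y(t')=y'$. By \eqref{LY} with
$\theta=1/2$, as long as $\tp(s,y(s))>0$,
\[
\frac{d}{ds}\left(e^{A_{1/2}s}\,\tp(s,y(s))\right)
\geq e^{A_{1/2}s}\Big(\frac{g^2}2-Lg|\dot y|\Big)
\geq-\frac{L^2}{2}e^{A_{1/2}s}|\dot y|^2\,.
\]
Integrating from $s=t$ to the first zero of $\tp(s,y(s))$ gives \eqref{harnack}.\qed

\subsection{Proof of \eqref{finite}}

Let $\chi$ be smooth, with $\chi=0$ on $B_{1/2}$ and $\chi=1$ outside $B_1$. The function
$\psi(t,x):=r^2\chi^2((\Phi(0,t,x)-y_0)/r)$ satisfies $D_t\psi=0$, $|\n\psi|^2\leq C\psi$
and $|\Delta\psi|\leq C$. For $\delta>0$ we set
\[
\bar p:=q(t)(\psi+\delta)\,,\qquad q(t):=\frac{c_0}{s}\,e^{(K+1)(t-t_1)/s}\,.
\]
For $t_1\leq t\leq t_1+s$ we have
\[
D_t\bar p-\mu\bar p\Delta\bar p-|\n\bar p|^2-\bar p\,G\geq(q'-Cq^2-Kq)(\psi+\delta)\geq0\,,
\]
provided that $Cc_0e^{K+1}\leq1$. By hypothesis $p\leq\bar p$ on the parabolic boundary of
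the tube over $[t_1,t_1+s]\times B_r(y_0)$. We apply the comparison principle and let
$\delta\to0$.\qed

\section{The speed of the front}\label{s:front}

\subsection{Amplified and shifted copies of the solution}

The next lemma is the central estimate of the paper. Combinations of $p$, $p_t$ and $\n p$
that come from exact symmetries of \eqref{pme} were used in \cite{CVW}. The term
$\phi|\n p|$ is the infinitesimal form of the convolutions with variable radius of
Caffarelli \cite{Caf}, which also appear in \cite{KZ}.

\begin{lem}[Ordering of the copies]\label{lem:key}
Let $A:=A_{1/2}+1$. Let $\eta\in C_c^\infty(B')$ satisfy $0\leq\eta\leq1$ and $\eta=1$ on
$B$, and define
\[
\phi(t,x):=e^{-\Lambda t}\,\eta(\Phi(0,t,x))\,.
\]
If $\Lambda$ is large enough, every approximate pressure satisfies
\[
w:=D_tp+Ap-\phi|\n p|>0\quad\text{ in }\TT(B')\,.
\]
\end{lem}

\begin{proof}
The constants $C$ below do not depend on $\Lambda\geq 0$, since $\phi\leq1$ and
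$|\n\phi|+|\Delta\phi|\leq C$. By \eqref{LY},
\begin{equation}\label{wlow}
w\geq p+\tfrac12g^2-\phi g\,.
\end{equation}
Thus $w>0$ wherever $\phi g=0$, and in particular on the parabolic boundary of $\TT(B')$.
If the lemma fails, there is a first time at which $w$ vanishes at some point. There
$\phi g>0$, so $w$ is smooth nearby. We have $w=0$, $\n w=0$, $\Delta w\geq0$ and
$D_tw\leq0$, whence
\begin{equation}\label{contact}
\LL w\leq0\,.
\end{equation}
The rest of the proof takes place at this point.

From \eqref{wlow} we get $p+g^2/2\leq\phi g$. In particular
\begin{equation}\label{small1}
g\leq2\phi\,,\qquad p\leq2\phi^2\,.
\end{equation}
Using $D_tp=\phi g-Ap$ and then \eqref{pressure}, we also get
\begin{equation}\label{small2}
p+g^2+|D_tp|+p|\Delta p|\leq C\phi g\,.
\end{equation}

Let $\nu:=\n p/g$ and $H:=|\n^2p|^2-|\n^2p\,\nu|^2$. In an orthonormal basis whose last
vector is $\nu$, we have $H=\sum_{i\leq N}\sum_{j<N}p_{ij}^2$. So $\sqrt H$ bounds all the
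second derivatives except $p_{NN}=\Delta p-\sum_{j<N}p_{jj}$, and \eqref{small2} gives
\begin{equation}\label{hess}
p|\n^2p|\leq C\phi g+Cp\sqrt H\,.
\end{equation}
Since $\Delta g=\nu\cdot\n\Delta p+H/g$, we have $\LL g=\nu_i\LL p_i-\mu pH/g$. Since
$\eta$ is carried by the flow, we have $D_t\phi=-\Lambda\phi$. Therefore \eqref{product}
yields
\[
\LL w=E_1+E_2+E_3\,,
\]
where
\begin{align*}
E_1&:=\Lambda\phi g+\mu\,\frac{p\phi H}{g}\,,\\
E_2&:=\LL(D_tp)+A\LL p-\phi\,\nu_i\LL p_i\,,\\
E_3&:=g\,(\mu p\Delta\phi+2\n p\cdot\n\phi)+2\mu p\n\phi\cdot\n g\,.
\end{align*}
By \eqref{Lbounds}, \eqref{Lp}, \eqref{small1}--\eqref{hess} and $|\n g|\leq|\n^2p|$,
\[
|E_2|+|E_3|\leq C\phi g+Cp\sqrt H
\leq C\phi g+\mu\,\frac{p\phi H}{g}+C\,\frac{pg}{\phi}\,.
\]
Finally $pg/\phi\leq2\phi g$ by \eqref{small1}. Hence $\LL w\geq(\Lambda-C)\phi g$, which
contradicts \eqref{contact} when $\Lambda>C$.
\end{proof}

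\subsection{Proof of Theorem \ref{th:lip}}

Passing to the limit in Lemma \ref{lem:key} gives $(i)$. After dividing $\kappa$ by $L$ we
also have $\tp_t+A\tp\geq\kappa|\n_y\tp|$ where $\tp>0$. We integrate along a segment that
starts in $\{\tp>0\}$ and obtain, for $y,y'\in B$ and $0\leq t\leq t+s\leq T_1$,
\begin{equation}\label{cone}
e^{As}\,\tp(t+s,y')\geq\tp(t,y)\quad\text{ if }\ |y'-y|\leq\kappa s\,.
\end{equation}
Taking $y'=y$ shows that $\{\tp>0\}=\{t>\tau(y)\}$. It then follows that
$\tau(y')\leq\tau(y)+|y'-y|/\kappa$ whenever the right-hand side is less than $T_1$. Also
$\tau>0$, by \eqref{finite} with $t_1=0$ and $s$ small. This proves $(ii)$.

To prove $(iii)$ we use $(ii)$ and \eqref{cone} in a ball slightly larger than $B$. Let
$y\in B$ with $\tau(y)<T_1$, and let $r\leq\kappa$ be small. Put
$s:=\min(\tau(y),r/\kappa)$ and $t_1:=\tau(y)-s$. By $(ii)$, $\tp(t_1,\cdot)=0$ in
$B_r(y)$.

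Suppose that $\tp\leq c_0\kappa r$ in $[t_1,\tau(y)]\times B_r(y)$. Since
$\kappa r\leq r^2/s$, \eqref{finite} gives $\tp(\tau(y),\cdot)=0$ in $B_{r/2}(y)$. A second
use of \eqref{finite}, on a short time interval, shows that $\tp(\cdot,y)$ vanishes for
some time after $\tau(y)$. This is absurd. So $\tp>c_0\kappa r$ somewhere in that cylinder,
and \eqref{cone} gives
\[
\max_{\overline B_r(y)}\tp(\tau(y),\cdot)\geq e^{-A}c_0\kappa r\,.
\]
We choose $r=\kappa(t-\tau(y))$ and apply \eqref{cone} once more. This gives
$\tp(t,y)\geq e^{-2A}c_0\kappa^2(t-\tau(y))$ when $t-\tau(y)$ is small. Larger values of
$t$ are reached by \eqref{cone} with $y'=y$. Decreasing $\kappa$ completes the proof.\qed

\section{Flat fronts}\label{s:flat}

\subsection{Materials}

Let $Q_r:=(-r,r)\times B_r$. For $e\in\R^N\setminus\{0\}$ let
$\ell_e(t,x):=|e|^2t+e\cdot x$, so that $\ell_e^+$ is the pressure of a plane wave of
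\eqref{pme}. We say that $p$ is {\it $(\delta,e)$-flat} if
\[
(\ell_e-\delta)^+\leq p\leq(\ell_e+\delta)^+\quad\text{ in }Q_1\,.
\]
We use the main theorem of \cite{KKV}. After a translation, a scaling and an extension
across the free boundary, it reads as follows.

\begin{thm}[\cite{KKV}, Flatness implies smoothness]\label{th:KKV}
There exist $\delta_0,r_0\in(0,1/2)$ and $C>0$, depending only on $N$ and $m$, with the
following property. If a pressure $P$ of \eqref{pme} in $Q_1$ is $(\delta,e)$-flat, with
$\delta\leq\delta_0$ and $1/2\leq|e|\leq2$, then $P=\Pi^+$ in $Q_{r_0}$, where $\Pi$ is
$C^\infty$ and $\Vert\Pi-\ell_e\Vert_{C^2(Q_{r_0})}\leq C\delta$.
\end{thm}

We take $\delta_0$ so small that $|\n\Pi|\geq 1/8$ and $\Pi_t\geq1/8$.

\begin{defi}\label{def:blow}
Let $p_n$ be rescalings, at points of the front, of possibly different solutions. Let
$\tau_n$ be their arrival times. We call $(p_n)$ a blow-up sequence if the sizes $K_n$ tend
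to $0$ and if there are $A_n\to0$, $\theta_n\to1$ and $\kappa>0$ such that, on each compact
set and for $n$ large, $p_n$ is defined and
\begin{enumerate}
\item[(i)] $D_tp_n+A_np_n\geq\theta_n|\n p_n|^2$ where $p_n>0$;
\item[(ii)] $\tp_n(t,y)\geq\kappa(t-\tau_n(y))$;
\item[(iii)] $\tau_n$ converges uniformly to a function $\tau_\infty$, which is unbounded
from above on $\R^N$.
\end{enumerate}
\end{defi}

Note that the rescaling \eqref{rescale} replaces $A_\theta$ by $sA_\theta$ in \eqref{LY}.
When $r=s$ it leaves $(ii)$ unchanged.

Along a blow-up sequence the flows converge to the identity in $C^1_{loc}$. By $(iii)$, for
every $t'$ there is $y'$ such that $\tp_n(t',y')=0$ for $n$ large. Estimate
\eqref{harnack}, which only uses $(i)$, then shows that $(p_n)$ is locally bounded. By
Theorem \ref{th:standard} $(iii)$, a subsequence converges locally uniformly to a pressure
$P$ of \eqref{pme} in $\R\times\R^N$. The gradients converge in $\{P>0\}$ by parabolic
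estimates. In the limit, $(i)$ and $(ii)$ give
\begin{equation}\label{limit}
\{P>0\}=\{t>\tau_\infty(x)\}\,,\qquad P_t\geq|\n P|^2\ \text{ in }\{P>0\}\,.
\end{equation}

\subsection{Plane fronts and their perturbations}

\begin{lem}[Rigidity]\label{lem:rigid}
Let $P$ be a pressure of \eqref{pme} in $Q_\rho$ such that $\{P>0\}=\{\ell_e>0\}$ and
$P_t\geq|\n P|^2$ in this set. Then $P=\ell_e^+$ in $Q_{c\rho}$, where $c>0$ depends only
on $|e|$.
\end{lem}

\begin{proof}
Along the line $s\mapsto(t+s,x-2se)$, the function $\ell_e$ decreases at the rate $|e|^2$.
As long as $\ell_e>0$, the derivative of $P-\ell_e$ along this line is
\[
P_t-2e\cdot\n P+|e|^2\geq|\n P-e|^2\geq0\,.
\]
Since $P-\ell_e=0$ when the line reaches $\{\ell_e=0\}$, we get $P\leq\ell_e^+$ in
$Q_{c_1\rho}$ for some $c_1=c_1(|e|)$.

Choose $c\leq c_1$ such that the hyperplane $\{\ell_e(t_1,\cdot)=0\}$ meets $B_{c_1\rho}$
whenever $|t_1|<c\rho$, and fix such a time $t_1$. We have
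$\mu P\Delta P=P_t-|\n P|^2\geq0$. So $(\ell_e-P)(t_1,\cdot)$ is nonnegative and
superharmonic in $B_{c_1\rho}\cap\{\ell_e(t_1,\cdot)>0\}$. Suppose that it is not
identically zero. We move the origin of space-time to time $t_1$ and to a point of
$B_{c_1\rho}$ on the hyperplane. By Hopf's lemma there is $a_0\in(0,1)$ such that
$P(0,x)\leq a_0(e\cdot x)^+$ near $x=0$.

A front of smaller amplitude is slower. Indeed, take $a_0<a_1<a_2<a_3<1$ and
\[
\bar P:=a_1\left(a_2|e|^2t+e\cdot x+|x|^2\right)^+\,.
\]
Near the origin $a_1a_2|e|^2\geq2N\mu a_1\bar P+a_1^2|e+2x|^2$, and the flux associated
with $\bar P$ vanishes on its free boundary. So $\bar P$ is a super-solution in a small
cylinder $[0,s]\times\overline B_r$, and $\bar P\geq P$ at $t=0$. On $\{|x|=r\}$ we have
$\bar P(0,x)>P(0,x)$ where $e\cdot x\geq-r^2/2$, while $P$ vanishes for a short time where
$e\cdot x\leq-r^2/2$. After decreasing $s$, the comparison principle gives $P\leq\bar P$ in
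the cylinder. But at $x=-a_3te$, with $t>0$ small, $\bar P=0$ and $\ell_e>0$. This is a
contradiction.
\end{proof}

We now transfer Theorem \ref{th:KKV} to $(P)$ by a perturbation argument. It is the
nondegeneracy \eqref{nondeg} that turns closeness of two pressures into closeness of their
fronts.

\begin{lem}[Improvement of flatness]\label{lem:improve}
There exist $\lambda,\gamma\in(0,1)$ and $C_*>0$, depending only on $N$ and $m$, with the
following property. Let $p$ be a rescaling at a point of the front, defined near
$\overline{Q_1}$, of size $K\leq1$. Assume that $\tp\geq\kappa(t-\tau(y))$ at the points of
$Q_1$, where $0<\kappa\leq1$. If $p$ is $(\delta,e)$-flat, with
\[
\delta\leq\delta_0\,,\qquad 1/2\leq|e|\leq2\,,\qquad C_*K^\gamma\leq\kappa\delta\,,
\]
then its $(\lambda,\lambda)$-rescaling at the origin is $(\delta/2,e')$-flat, with
$|e'-e|\leq C_*\delta$.
\end{lem}

\begin{proof}
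Let $u$ be the density associated with $p$. Let $v$ solve \eqref{pme} in $Q_1$ with $v=u$
on the parabolic boundary, and let $P$ be its pressure. Since $(\ell_e\pm\delta)^+$ are
exact solutions, $P$ is $(\delta,e)$-flat. Hence $P=\Pi^+$ in $Q_{r_0}$, as in Theorem
\ref{th:KKV}.

Let $\mathcal G$ be the inverse of $-\Delta$ in $B_1$ with Dirichlet conditions. As
$u^m-v^m$ vanishes on $\partial B_1$,
\[
\partial_t\mathcal G(u-v)+u^m-v^m=\mathcal G\big(uh-\n\cdot(ub)\big)\,.
\]
We have $|b|+|h|\leq CK$ in $Q_1$, so the right-hand side is bounded by $CK$ in $L^2(B_1)$.
Multiplying by $u-v$ and integrating, we get
\[
\iint_{Q_1}|u-v|^{m+1}\leq\iint_{Q_1}(u-v)(u^m-v^m)\leq CK\,.
\]
Interpolation with the interior H\"older estimates provides $\gamma$ and $C_1$ such that
\[
|p-\Pi^+|\leq\beta:=C_1K^\gamma\quad\text{ in }Q_{r_0}\,.
\]
We may assume $K>0$ by increasing it slightly. Note that
$\beta/\kappa\leq C_1\delta/C_*$ is small when $C_*$ is large.

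Take a point of $Q_{r_0/2}$ in the closure of $\{p>0\}$ and follow its trajectory for a
time $2\beta/\kappa$. At the end point $p\geq2\beta$, and so $\Pi>0$. Hence
$\Pi\geq-C\beta/\kappa$ at the starting point. It follows that
\[
(\Pi-C\beta/\kappa)^+\leq p\leq(\Pi+C\beta/\kappa)^+\ \text{ in }Q_{r_0/2}\,,\qquad
|\Pi(0,0)|\leq C\beta/\kappa\,.
\]
By the equation, $\Pi_t=|\n\Pi|^2$ on $\{\Pi=0\}$, and this set passes within
$C\beta/\kappa$ of the origin. With $e':=\n\Pi(0,0)$, Taylor's formula therefore gives
\[
|\Pi-\ell_{e'}|\leq C\delta\lambda^2+C\beta/\kappa\quad\text{ in }Q_\lambda\,,
\quad\lambda\leq r_0/2\,.
\]
So the $(\lambda,\lambda)$-rescaling is
$(C\delta\lambda+C\beta/(\kappa\lambda),e')$-flat. We choose first $\lambda$ small, then
$C_*$ large.
\end{proof}

We fix $\alpha\in(0,\gamma]$ such that $\lambda^\alpha\geq1/2$.

\begin{lem}[Almost linear arrival times]\label{lem:linear}
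Let $(p_n)$ be a blow-up sequence with $\tau_\infty(y)=\xi\cdot y$, $\xi\neq0$, and set
$e:=-\xi/|\xi|^2$. For every $\delta>0$, $p_n$ is $(\delta,e)$-flat for $n$ large.
Moreover, for $n$ large, $\tau_n\in C^{1,\alpha}_{loc}(B_1)$ and $\n\tau_n\neq0$ in $B_1$.
\end{lem}

\begin{proof}
Since $\ell_e=(t-\xi\cdot x)/|\xi|^2$, \eqref{limit} and Lemma \ref{lem:rigid} show that
$p_n\to\ell_e^+$ locally uniformly. On a given compact set and for $n$ large, we thus have
$|p_n-\ell_e^+|\leq\delta/2$. We also have $p_n=0$ where $\ell_e\leq-\delta/2$, because
$\tau_n\to\tau_\infty$. Hence $(\ell_e-\delta)^+\leq p_n\leq(\ell_e+\delta)^+$ on that set.

Replacing $p_n$ by $|\xi|\,p_n(|\xi|t,x)$, we may assume that $|e|=1$. Fix
$\delta\leq\delta_0$ with $C_*\delta\leq(1-\lambda^\alpha)/2$. By the first step, for $n$
large and for all $y_0\in B_1$, the $(1,1)$-rescaling $\hat p$ of $p_n$ at the point of the
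front with label $y_0$ is $(\delta,e)$-flat. For $n$ large we also have
$C_*K_n^\gamma\leq\kappa\delta$.

The $(\lambda^k,\lambda^k)$-rescaling of $\hat p$ has size at most $\lambda^kK_n$, and the
same constant $\kappa$. By induction, Lemma \ref{lem:improve} shows that it is
$(\delta\lambda^{\alpha k},e_k)$-flat, where $e_0=e$ and
$|e_{k+1}-e_k|\leq C_*\delta\lambda^{\alpha k}$. The $e_k$ stay within $1/2$ of $e$ and
converge to some $\bar e\neq 0$. Consequently $|\ell_{\bar e}|\leq Cr^{1+\alpha}$ on the
part of the front of $\hat p$ that lies in $Q_r$, for $r\leq1$.

Now fix $n$. In the frame of $\hat p$, the point of the front with label $y$ has the
coordinates
\[
t=\tau_n(y)-\tau_n(y_0)\,,\qquad x=S(y-y_0)+\mathcal O(|y-y_0|^2)\,,
\]
where $S:=D_y\Phi_n(\tau_n(y_0),0,y_0)$; we have used that $\tau_n$ is Lipschitz. Therefore
\[
\tau_n(y)=\tau_n(y_0)-|\bar e|^{-2}\,\bar e\cdot S(y-y_0)+\mathcal O(|y-y_0|^{1+\alpha})\,,
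\]
uniformly with respect to $y_0\in B_1$. The conclusion follows.
\end{proof}

\section{Proof of Theorem \ref{th:partial}}\label{s:proof}

\begin{proof}[Proof of $(i)$ and $(iii)$]
Let $y\in\Reg$. Let $p_n$ be the $(1/n,1/n)$-rescalings at the corresponding point of the
front. Choose $\theta_n\to1$ so slowly that $A_{\theta_n}/n\to0$. By \eqref{LY},
\eqref{nondeg} and \eqref{rescale-tau}, $(p_n)$ is a blow-up sequence, and $\tau_\infty$ is
linear and not zero. Lemma \ref{lem:linear} gives $(i)$. For \eqref{pme} we normalize
$|e|=1$ as in that lemma. Then Theorem \ref{th:KKV} applies directly to $p_n$ for $n$
large, which gives $(iii)$.
\end{proof}

Rademacher's theorem does not show that $\Sigma$ is negligible, since $\n\tau$ might vanish
on a large set. We shall instead apply Theorem \ref{th:lip} again at small scales, with a
unit of time adapted to the solution.

Let $(t_0,x_0)$ be a point of the front. We label the trajectories by their positions at
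time $t_0$ and define, for small $r$,
\[
d(r):=t_0-\min_{\overline B_r(x_0)}\tau\,.
\]
This function is nondecreasing, and $d(r)\leq Cr$ by Theorem \ref{th:lip}. At time
$t_0-d(r)$ we have $\tp=0$ in $B_r(x_0)$. By \eqref{finite}, the label $x_0$ then stays in
the vacuum for a time $c_0r^2/M$. Hence
\begin{equation}\label{d}
c_0r^2/M\leq d(r)\leq Cr\,.
\end{equation}
We call $r$ {\it good} if $d(r/2)\geq d(r)/16$. If $k$ of the radii $2^{-j}$,
$j_0\leq j<n$, are not good, then \eqref{d} gives $4^{-n}\leq C\,16^{-k}$, that is
$k\leq n/2+C$. So the integers $j$ for which $2^{-j}$ is good have lower density at least
$1/2$.

\begin{lem}[Regular balls at good scales]\label{lem:hole}
There is $\sigma>0$, depending only on $N$ and $m$, such that the following holds for every
solution and every point $(t_0,x_0)$ of its front. For all sufficiently small good $r$, the
ball $B_r(x_0)$ contains a ball of radius $\sigma r$ included in $\Phi(t_0,0,\Reg)$.
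\end{lem}

\begin{proof}
Otherwise, for each $n\geq2$, there are a solution, a point of its front and arbitrarily
small good radii for which the conclusion fails with $\sigma=1/n$. Let $p_n$ be the
$(r_n,d(r_n))$-rescaling at that point, where $r_n$ is one of these radii. As $d(r)\to0$,
we can take $r_n$ so small that $K_n\leq1/n^2$, that $p_n$ is defined in $Q_n$, and that
Definition \ref{def:blow} $(i)$ holds there with $A_n=1/n$ and $\theta_n=1-1/n$. By
construction,
\[
\tau_n\geq-1\ \text{ in }\overline B_1\,,\qquad\tau_n(0)=0\,,\qquad
\min_{\overline B_{1/2}}\tau_n\leq-\frac1{16}\,.
\]

In particular $\tp_n(-1,\cdot)=0$ in $B_1$. Estimate \eqref{harnack} with $(t',y')=(0,0)$
bounds $\tp_n$ in $[-1,-1/32]\times B_1$, independently of $n$. So Theorem \ref{th:lip}
applies on this time interval, with constants independent of $n$. The functions
$\tau_n^*:=\min(\tau_n,-1/32)$ are thus uniformly Lipschitz in $B_{3/4}$, and
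\begin{equation}\label{unif}
\tp_n(t,y)\geq\kappa(t-\tau_n(y))\quad\text{ for }t\leq-1/32\,,\ y\in B_{3/4}\,.
\end{equation}
Along a subsequence, $\tau_n^*$ converges uniformly to a Lipschitz function $\tau^*$. It is
not constant, since $\tau^*(0)=-1/32$ and $\inf\tau^*\leq-1/16$. Hence $\tau^*$ has a
gradient $\xi\neq0$ at some $z\in B_{3/4}$, and necessarily $\tau^*(z)<-1/32$.

Choose $\rho_n\to0$ such that $n\rho_n\to\infty$ and
$\Vert\tau_n^*-\tau^*\Vert_\infty=o(\rho_n)$. Consider the $(\rho_n,\rho_n)$-rescaling of
$p_n$ at the point of the front with label $z$. By \eqref{rescale-tau}, its arrival time is
\[
y\mapsto\frac{\tau_n\big(z+\rho_n(y+o(1))\big)-\tau_n(z)}{\rho_n}\,,
\]
which converges locally uniformly to $\xi\cdot y$. In view of \eqref{unif}, these
rescalings form a blow-up sequence. By Lemma \ref{lem:linear}, $\tau_n$ is differentiable
with nonzero gradient in $B_{\rho_n/2}(z)$ for $n$ large. As $\rho_n/2>1/n$, this is a
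contradiction.
\end{proof}

We conclude with the dimension bound for mean porous sets of Koskela and Rohde \cite{KR};
see also \cite{BS}. It states that for each $\sigma'>0$ there is
$\ep=\ep(N,\sigma')\in(0,1)$ with the following property. {\it Let $E\subset\R^N$ be
compact. Suppose that, for each $x\in E$, the integers $j$ such that
$B_{2^{-j}}(x)\setminus E$ contains a ball of radius $\sigma'2^{-j}$ have lower density at
least $1/2$. Then $\dim_HE\leq N-\ep$.}

\begin{proof}[Proof of $(ii)$]
Let $y_*\in\omega_*$ and $t_*:=\tau(y_*)$. Let $F\subset\omega_*$ be a closed ball centered
at $y_*$, so small that $\Phi(t_*,\tau(y),\cdot)$ is $2$-bi-Lipschitz for every $y\in F$.
By $(i)$, the set $E:=\Phi(t_*,0,\Sigma\cap F)$ is compact. By Lemma \ref{lem:hole} and the
count of good radii, it satisfies the above hypothesis with $\sigma'=\sigma/4$. Hence
$\dim_H(\Sigma\cap F)\leq N-\ep$. Countably many such balls cover $\omega_*$.
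\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:time}]
By Theorem \ref{th:lip} $(ii)$ and $(iii)$, $\Gamma_t=\Phi(t,0,\{\tau=t\})$. Since $\tau$
is locally Lipschitz in $\omega_*$, Eilenberg's inequality \cite[2.10.25]{Fed} gives
\[
\int^*\mathcal H^{s-1}(E\cap\{\tau=t\})\,dt\leq C\,\mathcal H^s(E)
\]
for $s\geq1$ and compact $E\subset\omega_*$. We apply it to closed balls with $s=N$, and to
compact parts of $\Sigma$ with $s\downarrow N-\ep$. On $\Reg$ we use the implicit function
theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shear}]
Take $\omega=\{y_1<\inf I\}$ and $T=\infty$. Then
\[
\tau(y)=\frac{I(y_2)-y_1}{c+a(y_2)}\,,
\]
so $I$ is locally Lipschitz by Theorem \ref{th:lip}. Consider $(r_n,r_n)$-rescalings, with
$r_n\to0$, at a convergent sequence of points of the front. Let $c'>0$ be the limiting
value of $c+a$. A subsequence is a blow-up sequence, with $\partial_1\tau_\infty=-1/c'$.
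Its limit satisfies \eqref{limit} and $P_t=c'\partial_1P$. The set $\{P(0,\cdot)>0\}$ is a
Lipschitz epigraph, hence connected.

Suppose that $\limsup\partial_1\pi\leq0$ along points of $\{\pi>0\}$ converging to a free
boundary point. We center the rescalings at their projections on the front in the direction
$x_1$, and take $r_n=x_1-I(x_2)$. Then $P_t$ vanishes at $t=0$, $x=(1,0)$. But $P_t$ is a
nonnegative solution of the linearized equation in $\{P>0\}$. By the strong maximum
principle $P_t(0,\cdot)=0$ there, and \eqref{limit} gives $\n P(0,\cdot)=0$. This is
impossible, since $P$ vanishes on the front.

Finally, suppose that $I$ has one-sided derivatives $I'_\pm$ at a point, and rescale there.
Then $\tau_\infty(y)=(I'_\pm y_2-y_1)/c'$ for $\pm y_2\geq0$. We apply Lemma
\ref{lem:rigid} near a point of each of the two faces. It shows that $P(0,x)=e_\pm\cdot x$
on two open subsets of $\{P(0,\cdot)>0\}$, where $e_\pm:=-\xi_\pm/|\xi_\pm|^2$ and
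$\xi_\pm:=(-1,I'_\pm)/c'$. Positive solutions of \eqref{pme} are real analytic in space
\cite{Fri}. Hence $e_+=e_-$, that is $I'_+=I'_-$. The corresponding labels belong to
$\Reg$, and Theorem \ref{th:partial} $(i)$ applies.
\end{proof}

\end{document}
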